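\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[margin=3.2cm]{geometry}
\usepackage{hyperref}

\newtheorem{theoremintro}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definitionintro}{Definition}
\newtheorem{exampleintro}{Example}
\newtheorem*{hypothesis*}{Hypothesis}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{convention}[theorem]{Convention}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\REnd}{REnd}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator*{\colim}{colim}
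\newcommand{\op}{\mathrm{op}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\HH}{\mathbb{H}}

\title{Smooth dg categories and homotopy finiteness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Smooth dg category, finite type, finite domination, Novikov completion}
\subjclass[2020]{14A22 (primary), 16E45, 18G35}

\begin{document}

\begin{abstract}
We prove that a homologically smooth dg algebra over a field is of finite type, in the sense of To\"en and Vaqui\'e, as soon as each of its cohomology groups is finite-dimensional. The cohomology may be unbounded in both directions. For proper algebras this is a theorem of To\"en and Vaqui\'e. For coherent sheaves on a singular projective variety it is Kontsevich's homotopy finiteness conjecture, which Efimov proved in characteristic zero by resolving singularities. We also prove a relative version. The proofs rest on a criterion for finite domination in the style of Ranicki, with Novikov completions taken along the cohomological degree.
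\end{abstract}

\maketitle

\section{Introduction}

Noncommutative algebraic geometry studies a space through a dg category attached to it. Two conditions express that such a category is nonsingular. The first is smoothness, which says that the diagonal bimodule is perfect. The second, due to To\"en and Vaqui\'e \cite{TV}, is to be of finite type, which says that the category is finitely presented up to homotopy. Smoothness is a linear condition and can often be checked. Finite type is what one needs in order to construct moduli stacks of objects, or to descend a category to a small field. Finite type implies smoothness, while the field $k(x)$ shows that the converse fails. The problem is therefore to decide when a smooth category is of finite type.

To\"en and Vaqui\'e showed that properness suffices. Many categories are not proper but are still \emph{Hom-finite}: each space $\Hom(E,\Sigma^iF)$ is finite-dimensional, although infinitely many of them may be nonzero. Examples are bounded derived categories of singular projective varieties, singularity categories of isolated Gorenstein singularities, and cluster categories. Already the first example is the subject of a conjecture of Kontsevich, which Efimov \cite{Ef1} proved in characteristic zero using resolution of singularities. We settle the problem for all Hom-finite categories. The following statement collects the result and its first consequences.

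\begin{theoremintro}\label{thmA}
Let $k$ be a field, let $A$ be a smooth dg $k$-algebra with $\dim_kH^i(A)<\infty$ for every $i\in\mathbb Z$, and put $\mathsf T=\Perf(A)$. Then the following hold.
\begin{center}
\renewcommand{\arraystretch}{1.4}\small\upshape
\begin{tabular}{||p{3.6cm}|p{6.6cm}|c||}
\hline
\textbf{Extra conditions}&\textbf{Conclusion}&\textbf{Reference}\\
\hline\hline
--&$\mathsf T$ is of finite type&Corollary \ref{cor:hyp}\\
\hline
--&The moduli stack $\mathcal M_{\mathsf T}$ is locally geometric and locally of finite presentation&Corollary \ref{cor:cons}\\
\hline
--&$A$ is defined over a finitely generated field&Corollary \ref{cor:cons}\\
\hline
$k$ is countable&There are only countably many such $A$, up to quasi-isomorphism&Corollary \ref{cor:cons}\\
\hline
$\mathsf T=\mathsf C/\mathsf D$ up to summands, $\mathsf C$ of finite type&The thick subcategory $\mathsf D$ is generated by one object&Corollary \ref{cor:kernel}\\
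\hline
\end{tabular}
\end{center}
\end{theoremintro}

This is a special case of a relative theorem, for which we need the following hypotheses. Throughout, ``finite type'' is meant in the homotopical sense, even for an ordinary algebra.

\begin{hypothesis*}
Let $A$ be a dg $k$-algebra.
\begin{enumerate}[label=(\Roman*)]
\item $A$ satisfies Hypothesis (I) if it is a dg $R$-algebra for a finitely generated commutative $k$-algebra $R$, and every $H^i(A)$ is a finitely generated $R$-module.
\item $A$ satisfies Hypothesis (II) if $H^i(A)=0$ for $i\ll0$, and there is a morphism $R\to A$ from an ordinary algebra of finite type such that every $H^i(A)$ is a perfect left $R$-module.
\end{enumerate}
\end{hypothesis*}

\begin{exampleintro}
Every Hom-finite dg algebra satisfies Hypothesis (I), with $R=k$. In Hypothesis (II) the image of $R$ need not be central. One can take for $R$ the enveloping algebra of a finite-dimensional Lie algebra, or the group algebra of a group with a finite classifying space.
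\end{exampleintro}

\begin{theoremintro}[Corollary \ref{cor:hyp}]\label{thmB}
A dg algebra satisfying Hypothesis \textup{(I)} or Hypothesis \textup{(II)} is of finite type if and only if it is smooth.
\end{theoremintro}

Let us explain the proof when $R=k$. A formal argument reduces it to the following question. Suppose that a perfect $A$-$B$-bimodule is perfect over $B$. Is this fact witnessed by finitely many equations in $B$? If $A$ is proper there is nothing to witness, since every perfect bimodule is then perfect over $B$. In general, we regard the degree as a coordinate on $A$, with two ends at $\pm\infty$. The differential of a finite cell bimodule involves finitely many elements of $A$. It therefore moves the degree by a bounded amount, and extends to the following completions.

\begin{definitionintro}
Let $Q^+$ (resp.\ $Q^-$) be the quotient of $\End_k(A)$ by the ideal of maps that vanish on $A^i$ for $i\gg0$ (resp.\ $i\ll0$). For a dg algebra $B$, let $\Lambda^+$ (resp.\ $\Lambda^-$) be the dg algebra whose elements of degree $m$ are the series $\sum_jq_j$ with $q_j\in(Q^\pm)^j\otimes B^{m-j}$ and $q_j=0$ for $j\gg0$ (resp.\ $j\ll0$). Right multiplication gives morphisms $A^{\op}\otimes B\to\Lambda^\pm$.
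\end{definitionintro}

\begin{theoremintro}[Corollary \ref{cor:ranicki}]\label{thmC}
Let $A$ be smooth and Hom-finite, and let $B$ be any dg algebra. A perfect $A$-$B$-bimodule $M$ is perfect over $B$ if and only if both complexes $M\otimes^{\mathbf L}_{A^{\op}\otimes B}\Lambda^\pm$ are acyclic.
\end{theoremintro}

A contracting homotopy over $\Lambda^\pm$ can be truncated to a finite sum, at the cost of an error that moves degrees towards zero. This finite sum is the required witness.

We close with the relation to earlier work. Theorem \ref{thmC} is modelled on Ranicki's criterion for complexes over a Laurent polynomial ring \cite{Ra}, which H\"uttemann and Steers extended to strongly $\mathbb Z$-graded rings \cite{HS}. Truncating a Novikov contraction is a standard device in that subject. Germs of operators at infinity come from Pedersen and Weibel \cite{PW}. The use of Hochschild cochains with coefficients in operators modulo those of finite rank, to describe a smooth category at infinity, is due to Efimov \cite{Ef2}. The new step is Theorem \ref{thm:novikov}, in which smoothness takes over the role played in \cite{Ra} by the invertible variable.

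We do not know that Theorem \ref{thmA} has been conjectured in print in this generality. In the geometric case, Efimov \cite{Ef1} proves more than finite type. Using \cite{KL}, he presents the category as a quotient of a smooth and proper one. Such a presentation does not exist for every category of finite type \cite{Ef3}, and our method does not decide whether it exists for every Hom-finite one.

\section{Background and notation}

We fix a field $k$, and undecorated tensor products are over $k$. Complexes are graded cohomologically, $\Sigma$ is the shift, and the Koszul sign rule is understood. We put $A^e=A\otimes A^{\op}$. An $A$-$B$-bimodule has a left action of $A$ and a right action of $B$. It is \emph{perfect} if it is compact in the derived category of bimodules, and \emph{$B$-perfect} if it is perfect as a right $B$-module. It is a \emph{finite cell bimodule} if it has a finite filtration whose quotients are shifts of $A\otimes B$. We write $\Loc(\mathsf S)$ for the localising subcategory generated by $\mathsf S$.

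\subsection*{Smoothness and finite type}

\begin{definition}
A dg algebra $A$ is \emph{smooth} if it is perfect as an $A$-$A$-bimodule. It is \emph{of finite type} if the derived mapping space $\Map(A,-)$ commutes with filtered colimits of dg algebras. A dg category is of finite type if it is Morita equivalent to such an algebra.
\end{definition}

We use the following known results.

\begin{theorem}\label{thm:known}\leavevmode
\begin{enumerate}
\item \textup{\cite[\S2]{TV}} A dg algebra is of finite type if and only if it is a homotopy retract of a finite cell algebra, that is, of some $k\langle x_1,\dots,x_n\rangle$ with $dx_i\in k\langle x_1,\dots,x_{i-1}\rangle$. Finite type implies smoothness, and both properties are Morita invariant.
\item \textup{\cite[\S2]{TV}} If $B=\colim B_\alpha$ is a filtered colimit of dg algebras, then $\colim\Perf(B_\alpha)\to\Perf(B)$ is a quasi-equivalence.
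\item \textup{\cite[\S4.7.1]{Lur}} The space of $A$-$B$-bimodule structures on a right $B$-module $P$ is naturally equivalent to $\Map(A,\REnd_B(P))$.
\item \textup{\cite{Ne,Th}} If $\mathsf S$ is a set of compact objects, every compact object in $\Loc(\mathsf S)$ lies in the thick subcategory generated by $\mathsf S$. If $M$ is a perfect bimodule, then $M\oplus\Sigma M$ is quasi-isomorphic to a finite cell bimodule.
\item \textup{\cite[\S\S2--3]{Ef1}} A dg quotient of a smooth dg category is smooth. The dg quotient of a dg category of finite type by one object is of finite type.
\end{enumerate}
\end{theorem}

The next three lemmas are formal and well known to experts.

\begin{lemma}\label{lem:smooth}
If $A$ is smooth, every $B$-perfect $A$-$B$-bimodule $M$ is perfect.
\end{lemma}
\begin{proof}
The bimodule $M=A\otimes^{\mathbf L}_AM$ lies in the thick subcategory generated by $(A\otimes A)\otimes_AM=A\otimes M$, which is perfect.
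\end{proof}

\begin{lemma}\label{lem:criterion}
A smooth dg algebra $A$ is of finite type if and only if it has the following property.
\begin{enumerate}[label=\textup{(P)}]
\item Let $B=\colim_{\alpha\ge0}B_\alpha$ be a directed colimit, and let $M_0$ be a perfect $A$-$B_0$-bimodule. If $M_0\otimes^{\mathbf L}_{B_0}B$ is $B$-perfect, then $M_0\otimes^{\mathbf L}_{B_0}B_\alpha$ is $B_\alpha$-perfect for some $\alpha$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathcal X(B)$ be the $\infty$-groupoid of $B$-perfect $A$-$B$-bimodules. By Lemma \ref{lem:smooth} it is a union of components of the $\infty$-groupoid of perfect bimodules. Apply Theorem \ref{thm:known}(2) to the algebras $A^{\op}\otimes B_\alpha$. It shows that $\theta\colon\colim\mathcal X(B_\alpha)\to\mathcal X(B)$ is an inclusion of components, and that $\theta$ is an equivalence for all systems exactly when (P) holds.

Now forget the action of $A$. By Theorem \ref{thm:known}(2), $\theta$ lies over an equivalence between spaces of perfect modules. Let $P$ be a perfect $B$-module, with compatible models $P_\beta$ for large $\beta$. By Theorem \ref{thm:known}(3), the map on fibres over $P$ is
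\[\colim\Map(A,\REnd_{B_\beta}(P_\beta))\longrightarrow\Map(A,\REnd_B(P)),\]
and $\REnd_B(P)=\colim\REnd_{B_\beta}(P_\beta)$. So $\theta$ is an equivalence if $A$ is of finite type. The converse follows by taking $P=B$.
\end{proof}

\begin{lemma}\label{lem:kernel}
Let $\mathsf D$ be a thick subcategory of $\mathsf C=\Perf(S)$. If $\mathsf C$ and $\mathsf C/\mathsf D$ are of finite type, then $\mathsf D$ is generated by one object.
\end{lemma}
\begin{proof}
For a finite set $\alpha$ of objects of $\mathsf D$, let $S_\alpha$ be the endomorphism algebra of $S$ in the Drinfeld quotient $\mathsf C/\alpha$. Then $S_\infty=\colim S_\alpha$ is Morita equivalent to $\mathsf C/\mathsf D$, so its identity lifts to a map $S_\infty\to S_\alpha$. Since $S$ is of finite type, the composite $S\to S_\infty\to S_\beta$ is homotopic to the canonical map for some $\beta\supseteq\alpha$. Hence $\mathsf C\to\mathsf C/\beta$ annihilates $\mathsf D$, and the sum of the objects in $\beta$ generates $\mathsf D$.
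\end{proof}

\subsection*{Twisted complexes}

Let $S$ be an ordinary algebra of finite global dimension, and let $\K_S$ be the dg category of complexes of projective left $S$-modules. An acyclic object of $\K_S$ has projective cycles, so it is contractible. Thus quasi-isomorphisms in $\K_S$ are homotopy equivalences, and all objects of $\K_S$ are h-projective.

For a dg algebra $B$, let $\K_S\otimes B$ have the same objects as $\K_S$, and morphism complexes $\Hom_S(X,Y)\otimes B$. We say that the elements of $\Hom^j_S(X,Y)\otimes B$ have \emph{displacement} $j$. Every morphism is a finite sum of such elements.

A \emph{twisted complex} $T$ over $\K_S\otimes B$ consists of $X=X_1\oplus\dots\oplus X_\ell$, with terms $X_t\in\K_S$, and an element $\delta\in\End_S(X)\otimes B$ of degree one. We require that $d\delta+\delta^2=0$, and that the component $X_t\to X_s$ of $\delta$ vanishes unless $s<t$. Twisted complexes form the pretriangulated hull of $\K_S\otimes B$, see \cite{BK}. In it,
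\[\End(T)=\End_S(X)\otimes B\quad\text{with differential}\quad D=d+[\delta,-].\]
The \emph{realisation} $|T|=(X\otimes B,d+\delta)$ is an $S$-$B$-bimodule, and is h-projective over $B$. Realisation is a dg functor and commutes with base change in $B$.

\subsection*{Germs at infinity and completions}

\begin{definition}
For $X,Y\in\K_S$ and $W\in\K_k$, put
\[\cE_S(X,Y;W)=\Hom_S(X,Y\otimes W).\]
Let $\cE^0_S$ be the subcomplex of maps vanishing on $X^i$ for $|i|\gg0$. Let $\cQ^+_S$ (resp.\ $\cQ^-_S$) be the quotient of $\cE_S$ by the maps vanishing on $X^i$ for $i\gg0$ (resp.\ $i\ll0$). Put $W^+_n=W/\sigma^{\ge n}W$ and $W^-_n=W/\tau^{\le-n}W$, where $\sigma$ and $\tau$ are the brutal and the canonical truncation. Define
\[\cN^\pm_S(X,Y;W)=\varprojlim_n\,\cQ^\pm_S(X,Y;k)\otimes W^\pm_n,\qquad
\widehat\cQ^\pm_S(X,Y;W)=\varprojlim_n\,\cQ^\pm_S(X,Y;W^\pm_n).\]
\end{definition}

All of these are dg functors of $X$, $Y$ and $W$. Indeed, composition with a homogeneous map preserves the vanishing conditions, and a map $W\to V$ of degree $j$ induces maps $W^\pm_{n+|j|+1}\to V^\pm_n$. There is a natural exact sequence
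\begin{equation}\label{eq:ses}
0\longrightarrow\cE^0_S\longrightarrow\cE_S\longrightarrow\cQ^+_S\oplus\cQ^-_S\longrightarrow0,
\end{equation}
and a natural commutative square
\begin{equation}\label{eq:square}
\begin{array}{ccc}
\Hom_S(X,Y)\otimes W&\longrightarrow&\cE_S(X,Y;W)\\
\downarrow&&\downarrow\\
\cN^\pm_S(X,Y;W)&\longrightarrow&\widehat\cQ^\pm_S(X,Y;W).
\end{array}
\end{equation}
An element of degree $m$ in $\cN^\pm_S(X,Y;W)$ is a series $\sum_jq_j$ with $q_j\in\cQ^\pm_S(X,Y;k)^j\otimes W^{m-j}$. The displacements $j$ that occur are bounded above for $\cN^+_S$, and bounded below for $\cN^-_S$.

Let $\Phi$ be any dg functor of $(X,Y,W)$ with this variance. Left and right multiplication on $B$ make $\Phi(-,-;B)$ a bimodule over $\K_S\otimes B$, so it extends to twisted complexes. We write $\Phi(T)$ for its value at $(T,T)$. This is $\Phi(X,X;B)$ with differential $d+[\delta,-]$.

\begin{definition}\label{def:novikov}
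A twisted complex $T$ is \emph{Novikov acyclic} if the image of $1_T$ is a coboundary in both $\cN^+_S(T)$ and $\cN^-_S(T)$.

A \emph{contraction at infinity} of $T$ is an element $h\in\End(T)$ of degree $-1$ with the following property. Write $1-Dh=\sum_jg_j$, where $g_j$ has displacement $j$. Then $g_j$ maps to zero in $\cQ^+_S(X,X;k)\otimes B$ for $j\ge0$, and to zero in $\cQ^-_S(X,X;k)\otimes B$ for $j\le0$.
\end{definition}

Novikov acyclicity is invariant under homotopy equivalence of twisted complexes, because the left vertical map in \eqref{eq:square} gives a map of bimodules.

\begin{lemma}\label{lem:truncate}
A Novikov acyclic twisted complex has a contraction at infinity.
\end{lemma}
\begin{proof}
There is a constant $c\ge1$ such that $D$ changes displacement by at most $c$. Write $1=D\eta^\pm$ in $\cN^\pm_S(T)$. Let $h^+$ be the sum of the finitely many terms of $\eta^+$ of displacement at least $-c$. Then all terms of $1-Dh^+=D(\eta^+-h^+)$ have negative displacement. In the same way we obtain a finite sum $h^-$ such that all terms of $1-Dh^-$ have positive displacement. By \eqref{eq:ses} with $W=k$, the pair $(h^+,h^-)$ lifts to an element $h\in\End_S(X)\otimes B$.
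\end{proof}

\section{Main results}

Let $R$ be an ordinary algebra of finite type. It is smooth, so it has a finite resolution $\Omega\to R$ by finitely generated projective bimodules. In particular it has finite global dimension. Let $\mathsf P\subseteq\D(R^e)$ consist of the complexes that are perfect as left $R$-modules. These are perfect bimodules by the left-hand version of Lemma \ref{lem:smooth}, and $\mathsf P$ is closed under $\otimes^{\mathbf L}_R$.

\begin{definition}\label{def:locfin}
A morphism of dg algebras $R\to A$, with $R$ as above, is \emph{locally finite} if
\begin{enumerate}[label=(\alph*)]
\item every $H^i(A)$ is a perfect left $R$-module, and
\item $A$ belongs to $\Loc(\mathsf P)\subseteq\D(R^e)$.
\end{enumerate}
\end{definition}

\begin{convention}
In this section $R\to A$ is locally finite and $A$ is smooth. Replacing $A$ by a quasi-isomorphic semifree extension of $R$, we assume that $A\in\K_R$. We fix a semifree bimodule resolution $\widetilde A\to A$, and put $\HH(Y)=\Hom_{A^e}(\widetilde A,Y)$.

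The functor $\HH$ preserves limits, surjections and quasi-isomorphisms. Since $A$ is smooth, it also preserves direct sums up to quasi-isomorphism.
\end{convention}

Let $\mathsf L\subseteq\K_R$ consist of the complexes with finitely generated terms and zero differential.

\begin{lemma}\label{lem:model}
The complex $A$ lies in the triangulated subcategory of $H^0(\K_R)$ generated by $\mathsf L$.
\end{lemma}
\begin{proof}
We prove this for every $X\in\K_R$ whose cohomology modules are perfect. We use induction on the largest projective dimension $e$ of these modules, which is finite. If $e=0$, there is a quasi-isomorphism $H^*(X)\to X$, and $H^*(X)\in\mathsf L$. If $e>0$, choose $L\in\mathsf L$ and a map $L\to X$ that is surjective on cohomology. The cohomology modules of its cone are the kernels of $L^i\to H^i(X)$. They are perfect, of projective dimension at most $e-1$.
\end{proof}

If $X,Y\in\K_R$, the left actions on $X$ and $Y$ make $\Phi_k(X,Y;W)$ an $R$-bimodule. The next lemma recovers the $R$-linear constructions from the $k$-linear ones.

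\begin{lemma}\label{lem:compare}
Let $\Phi$ be one of $\cE,\cE^0,\cQ^\pm,\cN^\pm$. For a bounded complex $P$ of finitely generated projective $R$-bimodules, there is a natural isomorphism
\[\Hom_{R^e}(P,\Phi_k(X,Y;W))\cong\Phi_R(P\otimes_RX,Y;W).\]
Moreover, the natural map $\Phi_R(X,Y;W)\to\Hom_{R^e}(\Omega,\Phi_k(X,Y;W))$ is a quasi-isomorphism.
\end{lemma}
\begin{proof}
For $\cE$ the isomorphism is the tensor--Hom adjunction. It respects the vanishing conditions at either end, because $P$ is bounded and finitely generated and $R$ lies in degree zero. This gives the case of $\cE^0$, and also that of $\cQ^\pm$ since $\Hom_{R^e}(P,-)$ is exact. That functor commutes with limits and with $-\otimes W^\pm_n$, which gives the case of $\cN^\pm$. The last map is then induced by the homotopy equivalence $\Omega\otimes_RX\to X$.
\end{proof}

In the same way, the left action of $A$ on itself makes $\Phi_k(A,A;W)$ an $A$-bimodule.

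\begin{proposition}\label{prop:sums}
For every $W\in\K_k$, the natural maps
\[\HH\big(\cQ^\pm_k(A,A;k)\otimes W\big)\longrightarrow\HH\big(\cQ^\pm_k(A,A;W)\big)\]
are quasi-isomorphisms.
\end{proposition}
\begin{proof}
Every $W$ is homotopy equivalent to a direct sum of shifts of $k$, and the source preserves direct sums in $W$. So it suffices to show that the target does too. By \eqref{eq:ses}, it is enough to show this for $\HH(\cE_k(A,A;W))$ and for $\HH(\cE^0_k(A,A;W))$. For the first of these, adjunction gives
\[\HH(\cE_k(A,A;W))=\Hom_A(\widetilde A,A\otimes W)\simeq A\otimes W.\]

For the second, let $\mathsf U\subseteq\D(A^e)$ be the thick subcategory of those $U$ for which
\[W\longmapsto\RHom_{A^e}(U,\cE^0_k(A,A;W))\]
preserves direct sums. We must show that $A\in\mathsf U$.

We claim that $\mathsf U$ contains $U_P=A\otimes^{\mathbf L}_RP\otimes^{\mathbf L}_RA$ for every $P\in\mathsf P$. Represent $P$ by a bounded complex of finitely generated projective bimodules. By Lemma \ref{lem:compare}, the functor in question is $\cE^0_R(P\otimes_RA,A;-)$. By Lemma \ref{lem:model} we may replace $P\otimes_RA$ by $P\otimes_RL$ with $L\in\mathsf L$. Adding a summand, we may assume that the terms of $L$ are free. As a complex of left modules, $P$ is homotopy equivalent to a bounded complex of finitely generated projectives. Hence $P\otimes_RL$ is homotopy equivalent to some $X\in\K_R$ with finitely generated terms. For such an $X$,
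\[\cE^0_R(X,A;W)^m=\bigoplus_i\Hom_R\big(X^i,(A\otimes W)^{i+m}\big)\]
preserves direct sums in $W$. This proves the claim.

The bar construction relative to $R$ exhibits the diagonal bimodule as the homotopy colimit of a sequence whose cones are shifts of the bimodules
\[A\otimes^{\mathbf L}_RA^{\otimes j}\otimes^{\mathbf L}_RA,\qquad j\ge0.\]
Here $A^{\otimes j}$ is the derived tensor power over $R$. By Definition \ref{def:locfin}(b) these powers lie in $\Loc(\mathsf P)$. So $A$ lies in the localising subcategory generated by the compact objects $U_P$. As $A$ is compact, Theorem \ref{thm:known}(4) gives $A\in\mathsf U$.
\end{proof}

Let $M$ be a finite cell $A$-$B$-bimodule. The endomorphisms of the free bimodule $A\otimes B$ are given by right multiplication on $A$ and left multiplication on $B$. Hence $M=|T_M|$ for a twisted complex $T_M$ over $\K_R\otimes B$. Its terms are shifts of $A$, and its element $\delta$ commutes with the left action of $A$. We may also view $T_M$ as a twisted complex over $\K_k\otimes B$.

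\begin{theorem}\label{thm:novikov}
If the finite cell bimodule $M$ is $B$-perfect, then $T_M$ is Novikov acyclic over $\K_R\otimes B$.
\end{theorem}
\begin{proof}
Put $T=T_M$, and work at first over $\K_k\otimes B$. Left multiplication is a morphism of dg algebras $A\to\End(T)$. So every $\Phi(T)$ is an $A$-bimodule, and \eqref{eq:square} gives a commutative square of $A$-bimodules
\[
\begin{array}{ccc}
A&\xrightarrow{\ \ e\ \ }&\cE_k(T)\\
{\scriptstyle\nu^\pm}\downarrow\ \ &&\downarrow\\
\cN^\pm_k(T)&\xrightarrow{\ \iota^\pm\ }&\widehat\cQ^\pm_k(T).
\end{array}
\]

\emph{Step 1: the composite $A\to\widehat\cQ^\pm_k(T)$ is zero in $\D(A^e)$.}
Consider the dg functor $\cC(X,Y;W)=Y\otimes\Hom_k(X,W)$, with its natural map to $\cE_k$. The map of $A$-bimodules $\cC(T)\to\cE_k(T)$ is the evaluation map
\[M\otimes_B\Hom_B(M,B)\longrightarrow\Hom_B(M,M).\]
It is a quasi-isomorphism, since $M$ is h-projective and perfect over $B$. Thus $e$ factors through $\cC(T)$ in $\D(A^e)$.

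On the other hand, the composite $\cC\to\cE_k\to\widehat\cQ^\pm_k$ is zero. Indeed, $W^+_n$ is bounded above, so a homogeneous map $X\to W^+_n$ vanishes on $X^i$ for $i\gg0$. Likewise a homogeneous map $X\to W^-_n$ vanishes on $X^i$ for $i\ll0$.

\emph{Step 2: the map $\HH(\iota^\pm)$ is a quasi-isomorphism.}
The element $\delta$ is strictly triangular and commutes with $A$. So the source and target of $\iota^\pm$ have compatible finite filtrations by $A$-bimodules, and on the quotients $\iota^\pm$ induces shifts of
\[\cN^\pm_k(A,A;B)\longrightarrow\widehat\cQ^\pm_k(A,A;B).\]
Applying $\HH$ to this map gives the inverse limit of the maps
\[\HH\big(\cQ^\pm_k(A,A;k)\otimes B^\pm_n\big)\longrightarrow\HH\big(\cQ^\pm_k(A,A;B^\pm_n)\big).\]
These are quasi-isomorphisms by Proposition \ref{prop:sums}, and both towers have surjective transition maps. Hence the limit is a quasi-isomorphism.

\emph{Step 3: passage to $R$.}
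We have $H^0\HH(Y)=\Hom_{\D(A^e)}(A,Y)$. So Steps 1 and 2 show that $\nu^\pm$ is zero in $\D(A^e)$. Therefore the composite $R\to A\to\cN^\pm_k(T)$ is zero in $\D(R^e)$. Its class is the image of the class of $1_T$ under
\[\cN^\pm_R(T)\longrightarrow\Hom_{R^e}(\Omega,\cN^\pm_k(T)).\]
This map is a quasi-isomorphism, by Lemma \ref{lem:compare} and the same finite filtration. So $1_T$ is a coboundary in $\cN^\pm_R(T)$.
\end{proof}

The argument in the opposite direction is elementary.

\begin{proposition}\label{prop:perfect}
Let $T$ be a twisted complex over $\K_R\otimes B$ with terms $X_1,\dots,X_\ell$ in $\mathsf L$. If $T$ has a contraction at infinity, then $|T|$ is a perfect $R$-$B$-bimodule.
\end{proposition}
\begin{proof}
Put $N=|T|$, and $N_I=\bigoplus_{i\in I}X^i\otimes B$ for an interval $I\subseteq\mathbb Z$. Let $h$ be the contraction at infinity. Then $g=1-Dh$ acts on $N$ as a chain map. Choose $C\ge1$ such that all terms of $g$, $h$ and $\delta$ have displacement in $[-C,C]$. By Definition \ref{def:novikov}, there is $n\ge C$ such that
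\[g(X^i\otimes B)\subseteq N_{[i-C,i-1]}\ \text{ for }i>n,\qquad g(X^i\otimes B)\subseteq N_{[i+1,i+C]}\ \text{ for }i<-n.\]
Put $I=[-n-C,n+C]$. Then $g$ preserves $N_I$, and it maps $N_{[-m,m]}$ into $N_{[-m+1,m-1]}$ whenever $m>n+C$. So for each $x\in N$ we have $g^r(x)\in N_I$ for all large $r$.

Put $m_t=n+2C+(\ell-t)C$, and
\[F=\bigoplus_{t=1}^{\ell}\ \bigoplus_{|i|\le m_t}X^i_t\otimes B\subseteq N.\]
The $X_t$ have zero differential, and $m_t+C\le m_s$ for $s<t$. So $F$ is a dg sub-bimodule. It is perfect, being a finite extension of the bimodules $X^i_t\otimes B$. It contains $N_I$ and $h(N_I)$.

Let $\pi\colon N\to N/F$ be the projection. Both $\pi g^r(x)$ and $\pi hg^r(x)$ vanish for large $r$. Hence $u=\sum_{r\ge0}\pi hg^r$ is a well-defined bimodule map of degree $-1$, and
\[du+ud=\sum_{r\ge0}\pi(1-g)g^r=\pi.\]
Thus $\pi$ is zero in the derived category, and $N$ is a direct summand of $F$ there.
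\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{thm:main}
If $R\to A$ is locally finite and $A$ is smooth, then $A$ is of finite type.
\end{theorem}
\begin{proof}
We verify property (P) of Lemma \ref{lem:criterion}. Let $B=\colim B_\alpha$, and let $M_0$ be a perfect $A$-$B_0$-bimodule. Write $M_\alpha$ and $M$ for its base changes to $B_\alpha$ and $B$, and suppose that $M$ is $B$-perfect. Replacing $M_0$ by $M_0\oplus\Sigma M_0$, we may assume that $M_0$ is a finite cell bimodule.

By Lemma \ref{lem:model}, $T_{M_0}$ lies in the triangulated subcategory generated by $\mathsf L$. So it is homotopy equivalent to a twisted complex $T_0=(X,\delta)$ over $\K_R\otimes B_0$ with terms in $\mathsf L$. Its base changes $T_\alpha$ and $T$ are homotopy equivalent to $T_{M_\alpha}$ and $T_M$. By Theorem \ref{thm:novikov} and Lemma \ref{lem:truncate}, $T$ has a contraction at infinity $h\in\End_R(X)\otimes B$.

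The element $h$ lifts to $\End_R(X)\otimes B_\alpha$ for some $\alpha$. The lift is a contraction at infinity provided that finitely many elements of $\cQ^\pm_R(X,X;k)\otimes B_\alpha$ vanish. They vanish in the colimit, so they vanish after increasing $\alpha$. By Proposition \ref{prop:perfect}, $M_\alpha\simeq|T_\alpha|$ is then a perfect $R$-$B_\alpha$-bimodule.

Finally, $R$ is of finite type, so it has property (P). Applying this to $M_\alpha$, we find that $M_\beta$ is $B_\beta$-perfect for some $\beta\ge\alpha$.
\end{proof}

When $R=k$, condition (b) of Definition \ref{def:locfin} is automatic, and condition (a) says that $A$ is Hom-finite.

\begin{corollary}\label{cor:ranicki}
Let $A$ be smooth and Hom-finite, and put $\Lambda^\pm=\cN^\pm_k(A,A;B)$. A perfect $A$-$B$-bimodule $M$ is $B$-perfect if and only if $M\otimes^{\mathbf L}_{A^{\op}\otimes B}\Lambda^\pm$ is acyclic for both signs.
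\end{corollary}
\begin{proof}
We may assume that $M$ is a finite cell bimodule. Its base change is then a finite cell $\Lambda^\pm$-module with endomorphism algebra $\cN^\pm_k(T_M)$. So the condition says that $T_M$ is Novikov acyclic. It is necessary by Theorem \ref{thm:novikov}. For sufficiency, use Lemma \ref{lem:model} to replace $T_M$ by a twisted complex with terms in $\mathsf L$, and apply Lemma \ref{lem:truncate} and Proposition \ref{prop:perfect}.
\end{proof}

\section{Examples of local finiteness}

We first check the hypotheses of the introduction. We then show that the finiteness assumption cannot be dropped.

\begin{corollary}\label{cor:hyp}
Let $A$ satisfy Hypothesis \textup{(I)} or Hypothesis \textup{(II)}. Then $A$ is of finite type if and only if it is smooth.
\end{corollary}
\begin{proof}
By Theorems \ref{thm:known}(1) and \ref{thm:main}, it suffices to find a locally finite morphism $R\to A$.

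Under Hypothesis (I) we may replace $R$ by a polynomial ring surjecting onto it. This ring is of finite type, since the cobar construction of the exterior coalgebra is a finite cell model for it. Its finitely generated modules are perfect, which gives (a). The bimodule $A$ is in the image of the restriction functor $\D(R)\to\D(R^e)$. This functor preserves direct sums and sends $R$ into $\mathsf P$, which gives (b).

Under Hypothesis (II), condition (a) is assumed. Each $R$-bimodule $\tau^{\le n}A$ has finitely many nonzero cohomology modules, so it lies in $\mathsf P$. Their homotopy colimit is $A$, which gives (b).
\end{proof}

\begin{example}
One infinite-dimensional cohomology group, in any positive degree, is enough for Theorem \ref{thmA} to fail. Let $n\ge2$, and let $\mathsf D\subseteq\Perf(\mathbb P^n)$ be generated by the skyscraper sheaves of infinitely many closed points. The quotient is smooth. It is not of finite type, by Lemma \ref{lem:kernel}, because every object of $\mathsf D$ has finite support. Let $A$ be the endomorphism algebra of $G=\bigoplus_{i=0}^n\mathcal O(i)$ in the quotient. Then $H^*(A)$ is the colimit of the groups $H^*(\mathbb P^n\setminus F,\mathcal End\,G)$, over the finite sets $F$ of chosen points. So $H^0(A)$ is finite-dimensional, and the only other nonzero group is $H^{n-1}(A)$.
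\end{example}

\begin{example}
The cohomological degree cannot be replaced by an arbitrary filtration with finite-dimensional pieces. Bestvina and Brady \cite{BB} constructed groups $\Gamma$ of type FP that are not finitely presented. The algebra $k\Gamma$ is smooth and is filtered by word length. It is not finitely presented, so it is not of finite type. What distinguishes the degree is that every homogeneous map, and in particular every homotopy, moves it by a bounded amount.
\end{example}

\section{Applications}

\subsection*{Hom-finite categories}

We prove the remaining assertions of Theorem \ref{thmA}. Recall that $\mathcal M_{\mathsf T}$ is the derived stack of $\mathsf T$-modules with finite-dimensional total cohomology on each object \cite[\S3]{TV}.

\begin{corollary}\label{cor:cons}
Let $A$ be smooth and Hom-finite, and put $\mathsf T=\Perf(A)$.
\begin{enumerate}
\item The stack $\mathcal M_{\mathsf T}$ is locally geometric and locally of finite presentation.
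\item There are a finitely generated subfield $k_0\subseteq k$ and a dg $k_0$-algebra $A_0$ with $A\simeq A_0\otimes_{k_0}k$.
\item If $k$ is countable, there are only countably many such $A$ up to quasi-isomorphism.
\end{enumerate}
\end{corollary}
\begin{proof}
By Corollary \ref{cor:hyp}, $A$ is of finite type. Assertion (1) holds for all dg categories of finite type by \cite[Theorem 3.6]{TV}. Next, $A$ is a homotopy retract of a finite cell algebra $F$. So it is quasi-isomorphic to the colimit of $F\xrightarrow{e}F\xrightarrow{e}\cdots$ for some endomorphism $e$. The pair $(F,e)$ is specified by finitely many integers and finitely many elements of $k$. This gives (2) and (3).
\end{proof}

\begin{corollary}\label{cor:kernel}
Let $\mathsf C=\Perf(S)$ be of finite type, for example smooth and proper, and let $\mathsf D\subseteq\mathsf C$ be a thick subcategory. If the Verdier quotient $\mathsf C/\mathsf D$ is Hom-finite, then $\mathsf D$ is generated by one object.
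\end{corollary}
\begin{proof}
The quotient is smooth by Theorem \ref{thm:known}(5), so it is of finite type by Corollary \ref{cor:hyp}. Now apply Lemma \ref{lem:kernel}.
\end{proof}

\subsection*{Examples from geometry}

\begin{example}
Ganatra \cite{Ga} proved that the wrapped Fukaya category of a non-degenerate Liouville manifold is smooth, and it is split-generated by finitely many Lagrangians. Suppose that the category is $\mathbb Z$-graded, and that the wrapped Floer cohomology groups between these Lagrangians are finite-dimensional in each degree. Then Theorem \ref{thmA} applies. No Weinstein structure is needed.
\end{example}

\begin{example}
We indicate how Kontsevich's conjecture fits into this picture. Let $X$ be proper over a perfect field. Then $\D^b_{\mathrm{coh}}(X)$ is Hom-finite, has a generator \cite{Ro}, and is smooth \cite[Theorem 6.3]{Lun}. So it is of finite type. The case of a separated scheme of finite type follows by Nagata compactification and Theorem \ref{thm:known}(5). In characteristic zero this is Efimov's theorem \cite{Ef1}. He asked there about positive characteristic, where resolution of singularities has since been announced \cite{Res}. The argument here uses neither resolutions nor alterations.
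\end{example}

\begin{thebibliography}{Lun10}

\bibitem[BB97]{BB} M.~Bestvina and N.~Brady, \emph{Morse theory and finiteness properties of groups}, Invent. Math. 129 (1997).

\bibitem[BK90]{BK} A.~Bondal and M.~Kapranov, \emph{Enhanced triangulated categories}, Mat. Sb. 181 (1990).

\bibitem[Ef17]{Ef2} A.~Efimov, \emph{Categorical formal punctured neighborhood of infinity, I}, arXiv:1711.00756.

\bibitem[Ef20a]{Ef1} A.~Efimov, \emph{Homotopy finiteness of some DG categories from algebraic geometry}, J. Eur. Math. Soc. 22 (2020); arXiv:1308.0135.

\bibitem[Ef20b]{Ef3} A.~Efimov, \emph{Categorical smooth compactifications and generalized Hodge-to-de Rham degeneration}, Invent. Math. 222 (2020).

\bibitem[Ga13]{Ga} S.~Ganatra, \emph{Symplectic cohomology and duality for the wrapped Fukaya category}, arXiv:1304.7312.

\bibitem[HS17]{HS} T.~H\"uttemann and L.~Steers, \emph{Finite domination and Novikov homology over strongly $\mathbb Z$-graded rings}, Israel J. Math. 221 (2017).

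\bibitem[KL15]{KL} A.~Kuznetsov and V.~Lunts, \emph{Categorical resolutions of irrational singularities}, Int. Math. Res. Not. (2015).

\bibitem[Lun10]{Lun} V.~Lunts, \emph{Categorical resolution of singularities}, J. Algebra 323 (2010).

\bibitem[Lur17]{Lur} J.~Lurie, \emph{Higher Algebra}, 2017.

\bibitem[Ne92]{Ne} A.~Neeman, \emph{The connection between the $K$-theory localization theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel}, Ann. Sci. \'Ecole Norm. Sup. 25 (1992).

\bibitem[PW85]{PW} E.~Pedersen and C.~Weibel, \emph{A nonconnective delooping of algebraic $K$-theory}, in: Lecture Notes in Math. 1126, Springer, 1985.

\bibitem[Ra95]{Ra} A.~Ranicki, \emph{Finite domination and Novikov rings}, Topology 34 (1995).

\bibitem[Res26]{Res} \emph{Resolutions}, Lean formalization of resolution of singularities and semistable reduction, 2026, \url{https://www.math.ias.edu/~bhatt/resolutions/}.

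\bibitem[Ro08]{Ro} R.~Rouquier, \emph{Dimensions of triangulated categories}, J. K-Theory 1 (2008).

\bibitem[Th97]{Th} R.~Thomason, \emph{The classification of triangulated subcategories}, Compositio Math. 105 (1997).

\bibitem[TV07]{TV} B.~To\"en and M.~Vaqui\'e, \emph{Moduli of objects in dg-categories}, Ann. Sci. \'Ecole Norm. Sup. 40 (2007); arXiv:math/0503269.

\end{thebibliography}

\end{document}
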